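\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\Aut}{\mathsf{Aut}}\newcommand{\End}{\mathsf{End}}
\newcommand{\Map}{\mathsf{Map}}\newcommand{\Nat}{\mathsf{Nat}}
\newcommand{\Fun}{\mathsf{Fun}}\newcommand{\PShv}{\mathsf{PShv}}
\newcommand{\Cat}{\mathsf{Cat}}\newcommand{\Rig}{\mathsf{Rig}}
\newcommand{\Alg}{\mathsf{Alg}}\newcommand{\Spaces}{\mathsf{Spaces}}
\newcommand{\Bord}{\mathsf{Bord}}\newcommand{\Obj}{\mathsf{Obj}}
\newcommand{\Sym}{\mathsf{Sym}}\newcommand{\Fib}{\mathsf{Fib}}
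\newcommand{\Conf}{\mathsf{Conf}}\newcommand{\Emb}{\mathsf{Emb}}
\newcommand{\Top}{\mathsf{Top}}\newcommand{\SO}{\mathsf{SO}}
\newcommand{\op}{\mathsf{op}}\newcommand{\id}{\mathsf{id}}
\newcommand{\sO}{\mathsf O}\newcommand{\sB}{\mathsf B}
\newcommand{\fB}{\mathfrak B}\newcommand{\uno}{\mathbf 1}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}\newcommand{\LL}{\mathbb L}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bDelta}{\mathbf\Delta}\newcommand{\bTheta}{\mathbf\Theta}

\begin{document}

\title{The full symmetry group of rigid braided categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the continuous group of autoequivalences of the $\infty$-category of rigid $\cE_{n-1}$-monoidal $(\infty,1)$-categories. For $n\geq 4$ it is the automorphism group of the operad $\cE_n$, and for $n=2,3$ it is $\sO(n)$. Ayala and Francis constructed a functorial action of $\Omega\sO(n)$ on each such category. Our result determines all functorial symmetries: for $n\geq 4$ they form the group $\Omega\Aut(\cE_n)$. The proof combines the 1-dimensional tangle hypothesis with the convergence of embedding calculus.
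\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The aim of this paper is to find every natural symmetry of a \bit{rigid higher braided-monoidal category}. Fix $n\geq 2$ and put $k=n-1$. A \bit{$k$-monoidal category} is an $\cE_k$-algebra among $(\infty,1)$-categories. It is \bit{rigid} if each object has a left and a right dual. The rigid ones form an $\infty$-category $\Rig_k$. A \bit{natural symmetry} is an automorphism of the identity functor of $\Rig_k$. So the natural symmetries form the loop group of the continuous group $\Aut(\Rig_k)$ of autoequivalences.

Ayala and Francis~\cite{AF1} showed that $\Omega\sO(n)$ acts by natural symmetries. They also showed that this action descends to actions of $\Omega S^{n-1}$ on the underlying category and of $\Omega\RP^{n-1}$ on the space of objects. They start from the \bit{basic action} of $\sO(n-1)\times\sO(1)$ on $\Rig_k$, which rotates the monoidal structure and reverses morphisms, and they expect it to extend to $\sO(n)$. We compute the whole group $\Aut(\Rig_k)$.

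The endomorphisms of the unit of a $k$-monoidal category form an $\cE_n$-algebra. From this we obtain, in \S\ref{sec.r}, a homomorphism
\[
r\colon \Aut(\Rig_{n-1})\longrightarrow \Aut(\cE_n)
\]
to the automorphism group of the $\infty$-operad of little $n$-disks. Our main result is the following.

\begin{theorem}\label{main}
\begin{enumerate}
\item For $n\geq 4$, the homomorphism $r$ is an equivalence:
\[
\Aut(\Rig_{n-1})~\simeq~\Aut(\cE_n).
\]
\item For $n=2,3$, there is an equivalence of continuous groups $\Aut(\Rig_{n-1})\simeq\sO(n)$.
\end{enumerate}
\end{theorem}

For $n\geq4$ the basic action therefore extends along the standard homomorphisms
\[
\sO(n-1)\times\sO(1)\longrightarrow\sO(n)\longrightarrow\Top(n)\longrightarrow\Aut(\cE_n),
\]
where $\Top(n)$ is the homeomorphism group of $\RR^n$. Even $\Top(n)$ is not the whole group: Krannich and Kupers proved that the last map is an equivalence only for $n\leq2$ \cite[Corollary~E]{KK1}.

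The consequences for individual categories hold for $(g,d)$-categories.\footnote{As in \cite{AF1}, these are the $(\infty,d)$-categories with only trivial cells above dimension $g$. Rigidity again asks only for duals of objects.} Put
\[
(G_n,M_n):=\begin{cases}\bigl(\sO(n),\,S^{n-1}\bigr)& n=2,3,\\ \bigl(\Aut(\cE_n),\,\Map(\cE_1,\cE_n)\bigr)& n\geq4.\end{cases}
\]
The group $\sO(1)$ acts on $M_n$, antipodally in the first case and by reversing $\cE_1$ in the second.

\begin{theorem}\label{main2}
Let $n\geq2$ and $1\leq d\leq g\leq\infty$.
\begin{enumerate}
\item The group $G_n$ acts on the $\infty$-category of rigid $(n-1)$-monoidal $(g,d)$-categories. So $\pi_{\leq g}\Omega G_n$ acts functorially on each of them.
\item For $g=\infty$ and every $d$, the group $\Omega G_n$ is the entire group of natural symmetries.
\item The action in {\rm(1)} descends to an action of $\Omega M_n$ on the underlying $(g,d)$-category, and to actions of $\Omega\bigl((M_n)_{h\sO(1)}\bigr)$ on its objects and on its morphisms. For $(g,d)=(\infty,1)$, these two groups are the entire groups of natural automorphisms of the underlying category and of the space of objects, respectively.
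\end{enumerate}
\end{theorem}

We deduce Theorem~\ref{main2} in \S\ref{sec.final}. Until then, $d=1$ and $g=\infty$.

Here is the idea behind Theorem~\ref{main}(1). Free rigid categories consist of tangles (\S\ref{sec.free}). Placing cubes along a tangle and then erasing the tangle produces an operation on $\cE_n$-algebras. Every autoequivalence of $\Rig_k$ respects the ingredients of this procedure (\S\ref{sec.recognition}). For $n\geq4$ the procedure loses no information, and it produces all the operations that one could expect (\S\ref{sec.calculus}). So $\Rig_k$ can be rebuilt from the operad $\cE_n$, compatibly with all automorphisms of either (\S\ref{sec.proof}).

\begin{remark}
Lurie \cite[Remarks~2.4.30 and~4.4.10]{Lu3} discusses actions of $\mathsf{PL}(n)$ on the framed bordism category and of $\sO(n)$ on $(\infty,n)$-categories with adjoints; see also \cite{F}. The automorphism groups of the theories of $(\infty,n)$-categories, without duals, were found by To\"en \cite{To} and Barwick--Schommer-Pries \cite{BSP}.

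Our geometric input is the tangle hypothesis of \cite{AF2} and the convergence theorem of Goodwillie, Klein, and Weiss. The description of embedding calculus by modules over the little disks operad is taken from Boavida de Brito--Weiss \cite{BW1}. Krannich--Kupers \cite{KK1,KK2} lifted it to bordism categories, and Theorem~\ref{convergence} is a version of that idea for framed tangles. The space $\Map(\cE_1,\cE_n)$ is known to be a double delooping of the space of long knots modulo immersions \cite{DH,Tu,BW2}. So the symmetries in Theorem~\ref{main2}(3) include those obtained by tying knots in strands.
\end{remark}

\begin{remark}
For finite $g$ we do not claim that Theorem~\ref{main2}(1) gives the group of natural symmetries. The equivalence in Theorem~\ref{main}(2) is obtained by recognizing the classifying space. We do not use the action constructed in \cite{AF1}, and we do not compare ours with it.
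\end{remark}

\begin{notation}
From now on, ``category'' means $(\infty,1)$-category.
\begin{itemize}
\item For $1\leq k\leq\infty$, the forgetful functor $U\colon\Rig_k\to\Cat$ has a left adjoint $F_k$. We put $T_k:=F_k(\ast)$. The category $\Rig_k$ is reflective in $\Alg_{\cE_k}(\Cat)$, and $\ast$ is a zero object.
\item By Dunn additivity, $\Rig_\infty$ is the category of commutative monoids in $\Rig_k$. The forgetful functor $\Rig_\infty\to\Rig_k$ has a left adjoint $\Sym$.
\item For $k=n-1$ finite, the deloop $\fB\colon\Alg_{\cE_n}(\Spaces)\to\Rig_k$ is the fully faithful left adjoint of $\cR\mapsto\End_\cR(\uno)$.
\item $\LL\subset\Alg_{\cE_n}(\Spaces)$ is the full subcategory of free algebras $A_J$ on finite sets $J$. The \bit{degree} of a point of $A_J$ is its class in $\pi_0A_J=\NN^J$.
\item $I=[0,1]$. Connected spaces are nonempty.
\end{itemize}
\end{notation}

\section{Free rigid categories}\label{sec.free}

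\subsection{Tangles}

A \bit{box map} between products of $n$ oriented 1-manifolds is a product of orientation-preserving smooth embeddings. Let $P$ be such a product. A \bit{framed embedding} $P\to\RR^n$ is a smooth embedding together with a homotopy, through fiberwise isomorphisms, from its derivative to one that carries the $i$-th factor positively onto the $i$-th axis for each $i$. Framed embeddings compose strictly with box maps, on either side.

Let $\Bord_\infty$ be the topological category of compact oriented 1-dimensional bordisms $W\subset I^\infty\times[0,t]$, cylindrical near the ends. For finite $k$, a morphism of $\Bord_k$ is such a bordism $W\subset I^k\times[0,t]$ together with a \bit{tube}. This is a framed embedding
\[
I^k\times W\longrightarrow I^k\times[0,t],
\]
cylindrical near the ends, that restricts to the inclusion at the center of $I^k$. Composition is concatenation, and the little $k$-cubes operad acts on morphisms of equal length $t$. Lengths are a contractible choice, so $\Bord_k$ presents a $k$-monoidal Segal space over $\Bord_\infty$.

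Up to homotopy, a tube amounts to a path from the unit tangent field of $W$ to the last basis vector. So $\Bord_k$ is a model for the category $\Bord_1^{\sf fr}(\RR^k)$ of \cite{AF2}, whose morphisms are tangles with a null-homotopy of the Gauss map to $\RP^k$.

\begin{theorem}[Tangle hypothesis, \cite{AF2}]\label{tangle}
For $1\leq k\leq\infty$, the univalent completion of $\Bord_k$ is $T_k$. The generator is the positive point with its standard framing. For $k=1,2,\infty$ the Segal space $\Bord_k$ is already complete.
\end{theorem}

The case $k=\infty$ is the 1-dimensional cobordism hypothesis \cite{Lu3}. The statement on completeness is recorded in the introduction of \cite{AF2}; for $k=2$ it rests on Hatcher's theorem \cite{Ha}.

\begin{terminology}\label{length}
An object of $T_k$ has an underlying oriented 0-manifold. The number of its points is the \bit{length} of the object, and the object is \bit{positive} if all of its points are. Endomorphisms of $T_k$ are classified by objects of $T_k$, and lengths multiply under composition. An object of length one is an iterated dual of the generator. So an endomorphism of $T_k$ is an equivalence if and only if it has length one.
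\end{terminology}

\subsection{Monoidal fibrations}

For a functor $q\colon E\to B$, write $E_b$ for the fiber over an object $b$. For $\beta\colon b\to b'$, write $E_\beta(e,e')$ for the space of morphisms $e\to e'$ over $\beta$. The functor $q$ is \bit{exponentiable} if base change along it preserves colimits. Equivalently, composition identifies $E_{\beta'\beta}$ with the coend of $E_\beta$ and $E_{\beta'}$, for all composable $\beta$ and $\beta'$ \cite{AF3}.

\begin{definition}
A morphism $q\colon E\to B$ in $\Rig_k$ is \bit{equifibered}\footnote{The term is from Barkan--Steinebrunner \cite{BS}.} if $E_{\uno}\simeq\ast$ and the tensor product induces an equivalence $E\times E\to(B\times B)\times_BE$. It is a \bit{monoidal fibration} if it is also exponentiable.
\end{definition}

Monoidal fibrations are stable under base change, and under the forgetful functor $\Rig_\infty\to\Rig_k$.

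\begin{lemma}\label{free}
Let $1\leq k\leq\infty$, let $\cC$ be a category, and let $q\colon E\to F_k\cC$ be a monoidal fibration. Put $E|\cC:=\cC\times_{F_k\cC}E$. Then $F_k(E|\cC)\to E$ is an equivalence.
\end{lemma}

\begin{proof}
Put $B=F_k\cC$. The slice $\Cat_{/B}$ is $k$-monoidal, and its $\cE_k$-algebras are the $k$-monoidal categories over $B$. The functor $-\times_BE\colon\Cat_{/B}\to\Cat$ is $k$-monoidal because $q$ is equifibered. It has a right adjoint $\Pi$ because $q$ is exponentiable. This adjunction lifts to $\cE_k$-algebras \cite[\S7.3.2]{Lu2}. We claim that $\Pi\cR$ is rigid whenever $\cR$ is. Granting this, the lemma follows from the equivalences
\[
\Map_{\Rig_k}(E,\cR)\simeq\Map_{(\Rig_k)_{/B}}(B,\Pi\cR)\simeq\Map_{\Cat_{/B}}(\cC,\Pi\cR)\simeq\Map_{\Cat}(E|\cC,\cR).
\]

We now prove the claim. An object of $\Pi\cR$ is a pair $x=(b,f)$ with $f\colon E_b\to\cR$. A morphism $(b,f)\to(b',f')$ over $\beta$ is a natural map $E_\beta(e,e')\to\cR(fe,f'e')$. The counit $\Pi\cR\times_BE\to\cR$ is monoidal.

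Let $b^\vee$ be a right dual of $b$. Taking right duals in $E$ is an equivalence $E_b^{\op}\simeq E_{b^\vee}$. Define $x^\vee=(b^\vee,f^\vee)$ by $f^\vee(e^\vee)=(fe)^\vee$. Let $\beta$ be the evaluation or the coevaluation of $b$. Since $q$ is equifibered, $E_\beta$ is a functor of a pair of objects of $E_b$, and taking mates identifies it with the mapping space functor of $E_b$. Through the corresponding mates in $\cR$, the effect of $f$ on mapping spaces thus defines an evaluation and a coevaluation for $x$ and $x^\vee$. By construction, these carry the evaluation and coevaluation of each $e\in E_b$ to those of $fe$.

Each of the two zigzag composites lies over an equivalence in $B$, so it is a natural transformation between functors to $\cR$. Its components are zigzag composites for the objects $fe$, hence are equivalences. So both composites are equivalences, and $x$ has a right dual. Left duals are treated in the same way.
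\end{proof}

\subsection{Labeled bordisms}

We define a category $\Bord_\infty(\cC)$ of labeled bordisms for two kinds of categories $\cC$.

First let $\cC$ be \bit{loop-free}: an ordinary category whose endomorphisms and isomorphisms are all identities. Label each boundary point of a bordism by an object of $\cC$. Label each arc by a morphism from the label of its initial point to that of its final point, and each circle by an object. Concatenation composes labels. A closed chain of morphisms in $\cC$ consists of identities of one object, and this object labels the resulting circle. This is the familiar description of a free compact closed category \cite{KL}.

Next let $k=n-1$ be finite, and let $\cC=\fB A$ with $A=A_J\in\LL$. We present $\cE_n$ by the operad of box maps $I^n\to I^n$ with disjoint interiors, and $\LL$ by the topological category of its free algebras. For an oriented 1-manifold $W$, let $X_W(A)$ be the space of finite sets of box maps
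\[
I^n\longrightarrow I^k\times(W\smallsetminus\partial W)
\]
with disjoint interiors, each labeled by an element of $J$. This is the factorization homology of $A$ over $I^k\times W$. It is strictly functorial in $A$, by substitution of cubes. Counting labels gives a \bit{degree} $X_W(A)\to\NN^J$. A morphism of $\Bord_\infty(\fB A)$ is a bordism $W$ with a point of $X_W(A)$.

\begin{prop}\label{labels}
In both cases, $\Bord_\infty(\cC)\to T_\infty$ is a monoidal fibration whose fiber over the positive point is $\cC$. Consequently, naturally in $\cC$,
\[
F_\infty\cC\simeq\Bord_\infty(\cC)\qquad\text{and}\qquad F_k\cC\simeq T_k\times_{T_\infty}F_\infty\cC .
\]
\end{prop}

\begin{proof}
The Segal space $\Bord_\infty(\cC)$ is symmetric monoidal under disjoint union, and it is visibly equifibered over $T_\infty$. It is complete because invertible morphisms carry trivial labels. It is rigid because a labeled point is dual to the opposite point with the same label.

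For exponentiability we must compute a coend over the labels of the 0-manifold along which two bordisms are glued. If $\cC$ is loop-free, eliminate its points one at a time by the Yoneda lemma. This gives the composed labels on arcs. Each new circle leaves the coend $\int^c\cC(c,c)$, which is the realization of the cyclic nerve of $\cC$, hence the set of objects of $\cC$. If $\cC=\fB A$, the required equivalence is $\otimes$-excision for factorization homology \cite{AF4}.

Now apply Lemma~\ref{free} to this fibration and to its base change along $T_k\to T_\infty$.
\end{proof}

\begin{observation}\label{counit}
The category $\fB A$ is presented, naturally in $A\in\LL$, by the topological category with one object whose morphisms are labeled sets of framed embeddings $I^n\to I^k\times(0,t)$ with disjoint interiors. Composing cubes with the tube defines a $k$-monoidal functor
\[
\varepsilon\colon T_k\times_{T_\infty}F_\infty(\fB A)\longrightarrow\fB A,
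\]
natural in $A$. Over the generator of $T_k$ it is the identity of $\fB A$. So $\varepsilon$ is the counit $F_k(\fB A)\to\fB A$.
\end{observation}

\begin{lemma}\label{operations}
Let $1\leq k\leq\infty$ and $m\geq0$. Evaluation on objects identifies $\Nat(U^{\times m},U)$ with the space of positive objects of $F_k\{1,\dots,m\}$. In particular, $\Aut(U)$ is the space of positive objects of length one in $T_k$.
\end{lemma}

\begin{proof}
By the Yoneda lemma, a natural transformation $U^{\times m}\to U$ is a functor $[p]\to F_k\bigl(\coprod_m[p]\bigr)$ natural in $[p]\in\bDelta$. Since $[0]$ is terminal, this consists of an object $y$ of $F_k\{1,\dots,m\}$ and a natural functor from $[p]$ to the fiber over $y$. By Proposition~\ref{labels}, this fiber is a product with one factor $[p]$ for each positive point of $y$ and one factor $[p]^{\op}$ for each negative point. There is exactly one natural functor $[p]\to[p]$, and there is no natural functor $[p]\to[p]^{\op}$. This proves the first statement. The positive objects of length one are the iterated double duals of the generator, and these define automorphisms of $U$. The second statement follows by Terminology~\ref{length}.
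\end{proof}

\section{Recognizing the forgetful functor}\label{sec.recognition}

In this section we show that $U\alpha\simeq U$ for every autoequivalence $\alpha$ of $\Rig_k$, and we define $r$.

\subsection{The free object}

The subobjects of an object of $\Rig_k$ are its replete rigid $k$-monoidal subcategories. Call a morphism \bit{extremal} if it factors through no proper subobject of its target. An extremal morphism is essentially surjective, since the full subcategory on its image is a subobject. So every morphism out of $T_k$ lifts along every extremal morphism.

\begin{prop}\label{generator}
Let $1\leq k\leq\infty$. Every autoequivalence $\alpha$ of $\Rig_k$ satisfies $\alpha T_k\simeq T_k$.
\end{prop}

\begin{proof}
The object $P=\alpha T_k$ is nonzero and has the lifting property just stated. Choose a set $\Lambda$ of representatives for the morphisms of $P$. The morphism $F_k(\coprod_\Lambda[1])\to P$ is extremal, so it has a section $i$. Compose $i$ with the morphism to $F_k(\coprod_\Lambda[2])$ given by the long edges. This composite lifts along the extremal morphism
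\[
F_k\Bigl(\coprod\nolimits_\Lambda\bigl(\{0<1\}\amalg\{1<2\}\bigr)\Bigr)\longrightarrow F_k\Bigl(\coprod\nolimits_\Lambda[2]\Bigr),
\]
whose image contains no arc labeled $0<2$. So the image of $i$ contains no arc labeled $0<1$. Therefore $P$ is a retract of $F_k(X)$ for the set $X=\coprod_\Lambda\{0,1\}$.

Let $e$ be the corresponding idempotent of $F_k(X)$. For $x,y\in X$, let $N_{xy}$ be the number of points labeled $y$ in the object $e(x)$. The matrix $N$ is idempotent, and its rows have finite support. It is nonzero, since otherwise $e$ would be null and $P$ would be zero. The support of a nonzero row indexes a finite nonzero idempotent submatrix. Its trace is positive, so some $N_{yy}$ is positive, and $N_{yy}\geq N_{yy}^2$ forces $N_{yy}=1$.

Consider the composite $T_k\to F_k(X)\to P\to F_k(X)\to T_k$, in which the first morphism selects $y$ and the last sends the other generators to $\uno$. It has length one, so $T_k$ is a retract of $P$. Thus $\alpha^{-1}T_k$ is a nonzero retract of $T_k$. The corresponding idempotent of $T_k$ has length one, so it is an equivalence.
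\end{proof}

\subsection{The symmetric monoidal case}

\begin{prop}\label{symmetric}
The group $\Aut(\Rig_\infty)$ is contractible.
\end{prop}

\begin{proof}
Let $\alpha$ be an autoequivalence. Write $T=T_\infty$, and choose an equivalence $\alpha T\simeq T$. Then $\alpha$ acts on $(\Rig_\infty)_{/T}$. It preserves each of the following.
\begin{itemize}
\item The functor $\Obj=\Map(T,-)$, and so the class of objects $K$ with $\Obj(K)$ connected.
\item The morphisms that induce an equivalence on $\End(\uno)$. Indeed, these are the morphisms inverted by $\Map(K,-)$ for all such $K$.
\item The equifibered morphisms. Indeed, $\Rig_\infty$ is semiadditive, and the tensor product is the fold map.
\end{itemize}

Suppose $P\to T$ is equifibered, and let $P_+$ be its fiber over the positive point. Each morphism of $P$ is a tensor product of morphisms over connected bordisms. Those over circles lie in $\End(\uno)$, and those over arcs are mates of morphisms of $P_+$. So:
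\begin{itemize}
\item[$(*)$] A subobject of $P$ that contains $P_+$ and $\End(\uno)$ is all of $P$.
\end{itemize}

Let $Q=F_\infty[1]$ and $Q_0=F_\infty\{0,1\}$, regarded over $T$. Then $Q_0$ is a proper subobject of $Q$ that contains all objects and all of $\End(\uno)$. The same is true of $\alpha^{-1}Q_0\subset\alpha^{-1}Q$. By $(*)$, there is a morphism $Q\to\alpha^{-1}Q$ over $T$ that does not factor through $\alpha^{-1}Q_0$. Applying $\alpha$ gives a morphism $c\colon\alpha Q\to Q$ over $T$ that does not factor through $Q_0$. By $(*)$ again, $c$ carries some morphism of $(\alpha Q)_+$ to the arrow $0<1$. So $Q$ is a retract of $\alpha Q$ over $T$, and $\alpha^{-1}Q$ is a retract of $Q$ over $T$.

By Proposition~\ref{labels}, the functor $F_\infty\colon\bDelta\to(\Rig_\infty)_{/T}$ is fully faithful. So the idempotent that defines this retract is an endofunctor of $[1]$. It is not constant, since $\alpha^{-1}Q$ is not terminal over $T$. Hence $\alpha Q\simeq Q$ over $T$.

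Now $F_\infty[p]$ is an iterated pushout of copies of $Q$ along $T$, and $\alpha$ preserves or exchanges the two sections of $Q$. So $\alpha$ restricts to an autoequivalence of $\bDelta$, which is the identity or the reversal. Thus $U\alpha^{-1}$ is $U$ or $U^{\op}$. Taking duals identifies $U^{\op}$ with $U$.

Since $\Rig_\infty$ is semiadditive, a product-preserving functor from it to $\Cat$ lifts uniquely to commutative monoids \cite[\S2]{GGN}. Since it is a full subcategory of commutative monoids in $\Cat$, the map $\alpha\mapsto U\alpha$ is an inclusion of components into the space of functors $\Rig_\infty\to\Cat$. We have shown that its image is the component of $U$. This component is contractible by Lemma~\ref{operations}.
\end{proof}

For the rest of the paper, $k=n-1$ is finite and $G:=\Aut(\Rig_k)$. The group $G$ acts on the commutative monoids in $\Rig_k$, compatibly with the forgetful functor and with $\Sym$. By Proposition~\ref{symmetric}, this action on $\Rig_\infty$ is uniquely trivial.

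\begin{cor}\label{forget}
Every $\alpha\in G$ satisfies $U\alpha\simeq U$ and $\alpha F_k\simeq F_k$.
\end{cor}

\begin{proof}
Choose $\alpha T_k\simeq T_k$. Then $\alpha$ carries the unit $T_k\to T_\infty$ to another morphism that exhibits $T_\infty$ as $\Sym\, T_k$. This morphism sends the generator to a single point. After composing our choice with duality, we may assume that the point is positive. So $\alpha$ fixes the morphism $T_k\to T_\infty$. It also fixes $F_\infty[p]\to T_\infty$, naturally in $[p]$. Proposition~\ref{labels} now gives $\alpha F_k[\bullet]\simeq F_k[\bullet]$, and this cosimplicial object corepresents $U$.
\end{proof}

\subsection{The homomorphism $r$}\label{sec.r}

The functor $\End(\uno)\colon\Rig_k\to\Spaces$ is corepresented by $\fB A_{\{1\}}$, which is the cofiber of $F_k\{0,1\}\to F_k[1]$. By Corollary~\ref{forget}, each element of $G$ preserves this object. Its automorphism group is $\cE_n(1)\simeq\ast$. So $G$ fixes the functor $\End(\uno)$ canonically, and acts on its operad of natural operations.

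The space of $m$-ary operations is $A_{\{1,\dots,m\}}$. Consider the operations that become the identity whenever all variables but one are set to the unit. They form the component of degree $(1,\dots,1)$, which is $\cE_n(m)$. So $\cE_n$ is a $G$-invariant suboperad. This defines
\[
r\colon G\longrightarrow\Aut(\cE_n).
\]

\begin{observation}\label{Bequivariant}
By construction, the functor $\End(\uno)\colon\Rig_k\to\Alg_{\cE_n}(\Spaces)$ is equivariant along $r$. Hence so is its left adjoint $\fB$. Since Dunn additivity is equivariant for block sum, $r$ carries the basic action to the standard action of $\sO(n-1)\times\sO(1)$ on $\cE_n$.
\end{observation}

\section{Tangles from the operad $\cE_n$}\label{sec.calculus}

In this section, $A$ also denotes the forgetful functor $\LL\to\Spaces$. By the Yoneda lemma, the space of natural maps $A^m\to A$ is $A_{\{1,\dots,m\}}$. The maps that preserve total degree form the component $\cE_n(m)\simeq\Conf_m(\RR^n)$.

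\subsection{A connectivity estimate}

\begin{lemma}\label{connected}
Let $n\geq3$ and $m\geq0$. Let $M$ and $M'$ be monoids in $\Fun(\LL,\Spaces)$ whose underlying functors are $A^m$ and $A$, and whose multiplications add degrees. Then the space of degree-preserving monoid maps $M\to M'$ is connected.
\end{lemma}

\begin{proof}
Monoid maps are maps $X\to Y$ between the bar constructions $X=M^\bullet$ and $Y=(M')^\bullet$. The skeleta of $X$ present the space in question as the limit of a tower. Its first stage is $\Conf_m(\RR^n)$, which is connected. It suffices to show that all maps in the tower have connected fibers.

For $q\geq2$, a fiber at stage $q$ is a space of diagonal fillers from the latching map $L_qX\to X_q$ to the matching map $Y_q\to Y(\partial\Delta^q)$. By the Segal condition, $Y_q$ is the value of $Y$ on an inner horn. So the $q$-th matching map is a base change of the diagonal of the $(q-1)$-st. By induction, it is a base change of $M'\to(M')^{S^{q-2}}$. The fiber is therefore a space of diagonal fillers from $S^{q-2}\to D^{q-1}$ to
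\begin{equation}\label{latch}
\Nat(X_q,A)\longrightarrow\Nat(L_qX,A).
\end{equation}
Since the multiplications add degrees, only degree-preserving components occur. On these, (\ref{latch}) is the map from the initial vertex of the $q$-cube
\[
\{1,\dots,q\}\supset S\longmapsto\Conf_{m|S|}(\RR^n)
\]
to the limit of its other vertices. The edges of this cube forget blocks of $m$ points.

We claim that this map is $c$-connected for $c=(q-1)(n-2)+1$. The cube is a composite of $q$-cubes whose edges forget single points, so it suffices to treat one of those \cite[Proposition~1.8]{Go}. Take fibers in one direction. The result is a strongly cocartesian $(q-1)$-cube of complements of finite subsets of $\RR^n$, whose maps are $(n-1)$-connected. It is $c$-cartesian by the higher Blakers--Massey theorem \cite[Theorem~2.3]{Go}. This proves the claim.

The space of fillers is thus $(c-q)$-connected, and $c-q=(q-1)(n-3)\geq0$.
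\end{proof}

\subsection{Convergence}

For a compact 1-manifold $W$, let $\cO(W)$ be the poset of open subsets that are the disjoint union of a collar of $\partial W$ and finitely many open intervals.

\begin{theorem}[\cite{We,GW,GK}]\label{GKW}
Let $N$ be a manifold of dimension at least $4$, and fix a neat embedding of a neighborhood of $\partial W$ in $N$. For embeddings that agree with it near $\partial W$, restriction is an equivalence
\[
\Emb_\partial(W,N)\xrightarrow{~\simeq~}\lim_{V\in\cO(W)}\Emb_\partial(V,N).
\]
\end{theorem}

For a category $\cC$ over $T_\infty$, put $\cC(A):=\cC\times_{T_\infty}F_\infty(\fB A)$. Let $H(\cC)$ be the space of degree-preserving functors $\cC(A)\to\fB A$ that are natural in $A\in\LL$. The functor $\varepsilon$ of Observation~\ref{counit} is a point of $H(T_k)$.

\begin{theorem}\label{convergence}
Let $n\geq4$. For every category $\cC$ over $T_\infty$, pulling back $\varepsilon$ is an equivalence
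\[
\Map_{\Cat_{/T_\infty}}(\cC,T_k)\xrightarrow{~\simeq~}H(\cC).
\]
\end{theorem}

\begin{proof}
The space $H(\cC)$ is the fiber of
\[
\Nat\bigl(\cC(A),\fB A\bigr)\longrightarrow\Nat\bigl(\cC(A),\fB\pi_0A\bigr)
\]
over the degree. Since $F_\infty(\fB A)\to T_\infty$ is exponentiable, both terms carry colimits in $\cC$ to limits. So $H$ is represented by a category $\widehat T$ over $T_\infty$. We must show that the functor $T_k\to\widehat T$ classified by $\varepsilon$ is an equivalence.

The fiber of $F_\infty(\fB A)$ over a 0-manifold is $\fB M$, where $M$ is a product of copies of the monoids $A$ and $A^{\op}$. An object of $\widehat T$ over this 0-manifold is a degree-preserving natural monoid map $M\to A$. By Lemma~\ref{connected}, all such objects are equivalent. So our functor is essentially surjective.

We next show that it is fully faithful. Let $a$ and $b$ be objects of $\Bord_k$, and let $W$ be a bordism between their underlying 0-manifolds. These objects determine monoid maps $M_a\to A$ and $M_b\to A$. For an open $V\subset W$ that contains $\partial W$, define two spaces.
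\begin{itemize}
\item $E(V)$ is the space of framed embeddings $I^k\times V\to I^k\times[0,1]$ that agree with $a$ and $b$ near the ends.
\item $D(V)$ is the space of degree-preserving maps $X_V\to A$ of $(M_a,M_b)$-bimodules in $\Fun(\LL,\Spaces)$. The monoids act on $X_V$ by attaching cylinders.
\end{itemize}
The fibers of $T_k(a,b)$ and $\widehat T(a,b)$ over $W$ are $E(W)$ and $D(W)$. By Observation~\ref{counit}, the map between them composes cubes with the tube. The same formula defines maps $E(V)\to D(V)$, naturally in $V$. So it suffices to prove three statements.

\emph{The map $E(V)\to D(V)$ is an equivalence for $V\in\cO(W)$.} Let $V$ consist of a collar and $m$ intervals. Then $X_V$ is the free bimodule on $A^m$, so $D(V)\simeq\Conf_m(\RR^n)$ by evaluation on one cube in each interval. The same evaluation is an equivalence $E(V)\simeq\Conf_m(\RR^n)$, as one sees by shrinking the collar and the $m$ tubes.

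\emph{The map $D(W)\to\lim_{\cO(W)}D(V)$ is an equivalence.} Taking centers identifies $X_V(A)$, naturally in $V$, with a space of labeled finite subsets of the interior of $I^k\times V$. For a finite subset of $W$, the elements of $\cO(W)$ that contain it form a cofiltered poset. So $X_W\simeq\operatorname{colim}X_V$ by the Seifert--van Kampen theorem \cite[Theorem~A.3.1]{Lu2}. Colimits of bimodules are computed on underlying functors, and degrees can be checked on each $X_V$.

\emph{The map $E(W)\to\lim_{\cO(W)}E(V)$ is an equivalence.} The space $E(V)$ is the homotopy fiber of the unit tangent map
\[
\Emb_\partial(V,\RR^k\times[0,1])\longrightarrow\Map_\partial(V,S^k)
\]
over the constant map. Here the framings of $a$ and $b$ are used to make the boundary condition of the target constant. The source has the stated limit property by Theorem~\ref{GKW}. The target has it because $W\simeq\operatorname{colim}V$.
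\end{proof}

\section{Proof of main results}\label{sec.proof}

\subsection{Case $n\geq4$}

Let $\cF\subset\Rig_k$ be the full subcategory of objects $F_k\cC$, where $\cC$ is a finite disjoint union of objects of $\bDelta$. It is $G$-invariant by Corollary~\ref{forget}. We first recover $\Rig_k$ from $\cF$.

\begin{lemma}\label{dense}
The restricted Yoneda functor $N\colon\Rig_k\to\PShv(\cF)$ is fully faithful. Its image consists of those $X$ for which $X\circ F_k$ carries finite disjoint unions to products and restricts on $\bDelta$ to a complete Segal space.
\end{lemma}

\begin{proof}
Let $\cF'\subset\Alg_{\cE_k}(\PShv(\bDelta))$ consist of the free algebras on finite coproducts of representables. These are compact projective generators. So $\Alg_{\cE_k}(\PShv(\bDelta))$ is the category of product-preserving presheaves on $\cF'$ \cite[\S5.5.8]{Lu1}. The reflection onto $\Rig_k$ restricts to an essentially surjective functor $j\colon\cF'\to\cF$. The composite $j^*N$ is the inclusion of $\Rig_k$ in $\PShv(\cF')$. So for rigid $\cR$, the right Kan extension $j_*\cR$ is $N\cR$, and the counit $j^*j_*\cR\to\cR$ is an equivalence. In particular $N$ is fully faithful.

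Each $N\cR$ satisfies the stated conditions. Conversely, suppose that $X$ satisfies them. Then $\cR=j^*X$ is a $k$-monoidal category. Each of its objects is a point of $X(T_k)$, and so lies in the image of a monoidal functor $T_k\to\cR$. Thus $\cR$ is rigid. The unit $X\to j_*j^*X=N\cR$ becomes an equivalence after $j^*$, and $j^*$ is conservative.
\end{proof}

We next embed $\cF$ in a category built from $\cE_n$. For $S\in\Rig_\infty$, let $\Fib(S)\subset(\Rig_\infty)_{/S}$ be the full subcategory of monoidal fibrations.

\begin{definition}
Let $\Phi\to\Rig_\infty$ be the cartesian fibration classified by
\[
S\longmapsto\Fun\bigl(\LL,\Fib(S)\bigr)^{\op}.
\]
So an object is a pair $(S,\rho)$. A morphism $(S,\rho)\to(S',\rho')$ consists of $\varphi\colon S\to S'$ and a natural transformation $\eta\colon\varphi^*\rho'\to\rho$. It is \bit{linear} if, for each finite set $J$, the naturality square of $\eta$ for the fold map $A_J\to A_{\{1\}}$ is a pullback.
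\end{definition}

Equivalences are linear, and linear morphisms are closed under composition. The group $\Aut(\cE_n)$ acts on $\Phi$ through its action on $\LL$, and this action preserves linearity.

For $\theta\in\cF$, put $S=\Sym\,\theta$. Consider the category of pairs $(\rho,e)$, where $\rho\colon\LL\to\Fib(S)$ is a functor and
\[
e\colon\theta\times_S\rho(A)\longrightarrow\fB A
\]
is a morphism in $\Rig_k$, natural in $A$. This category has a terminal object. Indeed, write $\theta=F_k\cC$, so that $S=F_\infty\cC$. For $E,E'\in\Fib(S)$, Lemma~\ref{free} gives
\begin{equation}\label{restrict}
\begin{aligned}
\Map_{\Fib(S)}(E,E')&\simeq\Map_{\Cat_{/\cC}}(E|\cC,E'|\cC),\\
\Map_{\Rig_k}(\theta\times_SE,\fB A)&\simeq\Map_{\Cat}(E|\cC,\fB A).
\end{aligned}
\end{equation}
The monoidal fibration
\begin{equation}\label{rho}
\rho_\theta(A):=S\times_{T_\infty}F_\infty(\fB A)
\end{equation}
restricts over $\cC$ to $\cC\times\fB A$. So, with the morphism $e$ pulled back from $\varepsilon$, it represents the functor $E\mapsto\Map_{\Rig_k}(\theta\times_SE,\fB A)$.

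The categories of pairs $(\rho,e)$ depend contravariantly on $\theta$, by base change. Their opposites thus form a cartesian fibration over $\cF$ whose fibers have initial objects. These objects form a section, namely the left adjoint of the projection. Forgetting $e$ defines a functor
\[
\Psi\colon\cF\longrightarrow\Phi,\qquad\theta\longmapsto(\Sym\,\theta,\rho_\theta).
\]

\begin{observation}\label{Psiequivariant}
The definition of $\Psi$ by a universal property uses only the subcategory $\cF\subset\Rig_k$, the forgetful functor $\Rig_\infty\to\Rig_k$ and its left adjoint, the class of monoidal fibrations in $\Rig_\infty$, and the functor $\fB\colon\LL\to\Rig_k$. The group $G$ acts on these data. It acts trivially on $\Rig_\infty$ by Proposition~\ref{symmetric}, and through $r$ on $\LL$ by Observation~\ref{Bequivariant}. So $\Psi$ is equivariant along $r$.
\end{observation}

Let $\Phi_0\subset\Phi$ be the replete subcategory whose objects are those equivalent to values of $\Psi$, and whose morphisms are the linear ones.

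\begin{prop}\label{embedding}
For $n\geq4$, the functor $\Psi$ is an equivalence $\cF\simeq\Phi_0$.
\end{prop}

\begin{proof}
Let $\theta=F_k\cC$ and $\theta'=F_k\cD$. We compare mapping spaces over a fixed $\varphi\colon F_\infty\cC\to F_\infty\cD$. Regard $\cC$ as a category over $T_\infty$ through $\varphi$. By Proposition~\ref{labels}, the space of morphisms $\theta\to\theta'$ over $\varphi$ is $\Map_{\Cat_{/T_\infty}}(\cC,T_k)$. By (\ref{restrict}) and (\ref{rho}), the space of natural transformations $\eta\colon\varphi^*\rho_{\theta'}\to\rho_\theta$ is $\Nat(\cC(A),\fB A)$. The functor $\Psi$ acts by pulling back $\varepsilon$. By Theorem~\ref{convergence}, it remains to show that the linear $\eta$ are those in $H(\cC)$.

The spaces of objects of $\varphi^*\rho_{\theta'}(A)$ and $\rho_\theta(A)$ do not depend on $A$. Over a morphism of $F_\infty\cC$, the transformation $\eta$ is a natural map $X_{W'}(A)\to X_W(A)$, for certain bordisms $W'$ and $W$. The fiber of $X_{W'}(A_J)\to X_{W'}(A_{\{1\}})$ over a set of $m'$ cubes is $J^{m'}$. It maps to a fiber $J^m$ for $W$, naturally in $J$, hence by a map $\{1,\dots,m\}\to\{1,\dots,m'\}$. The map $J^{m'}\to J^m$ is bijective for all $J$ if and only if this last map is a bijection. That holds if and only if degrees are preserved. So $\eta$ is linear if and only if it preserves degrees.

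The degree is a symmetric monoidal functor to $\fB\pi_0A$. By Lemma~\ref{free}, its preservation can be checked over $\cC$.
\end{proof}

\begin{lemma}\label{invariant}
Let $n\geq4$ and $\beta\in\Aut(\cE_n)$. There are equivalences $\beta\Psi(F_k\cC)\simeq\Psi(F_k\cC)$ in $\Phi$, natural in the finite disjoint union $\cC$ of objects of $\bDelta$. In particular, $\Phi_0$ is invariant under $\Aut(\cE_n)$.
\end{lemma}

\begin{proof}
The $\cE_n$-algebras $A$ and $\beta^*A$ have the same underlying space. By Lemma~\ref{connected}, there is a natural degree-preserving map between their underlying monoids. It is an equivalence because $\cE_n(1)\simeq\ast$. So the underlying categories of $\fB(\beta^*A)$ and $\fB A$ are equivalent, naturally in $A$. Applying $F_\infty$ gives an equivalence $\beta\Psi(T_k)\simeq\Psi(T_k)$ over $T_\infty$.

By (\ref{rho}), the morphism $\Psi(F_k\cC)\to\Psi(T_k)$ is a cartesian lift of $F_\infty\cC\to T_\infty$. The action of $\beta$ preserves cartesian morphisms, and the lemma follows.
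\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
By Proposition~\ref{embedding} and Lemma~\ref{invariant}, the group $\Aut(\cE_n)$ acts on $\cF$, and each of its elements fixes the functor $F_k$ up to equivalence. By Lemma~\ref{dense}, the induced action on $\PShv(\cF)$ preserves $\Rig_k$. This defines a homomorphism
\[
s\colon\Aut(\cE_n)\longrightarrow G.
\]

The functor $N$ is $G$-equivariant, and $\Psi$ is equivariant along $r$. So the tautological action of $G$ on $\Rig_k$ is pulled back along $r$ from the action just defined. That is, $s\circ r\simeq\id$.

For the other composite, define $\Gamma\colon\LL\to\PShv(\Phi_0)$ by taking sections:
\[
\Gamma(A)(S,\rho):=\Map_{\Fib(S)}\bigl(S,\rho(A)\bigr).
\]
A morphism $(\varphi,\eta)$ acts by base change along $\varphi$ followed by composition with $\eta$. The functor $\Gamma$ is $\Aut(\cE_n)$-equivariant. The universal property of $\rho_\theta$ gives
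\[
\Gamma(A)(\Psi\theta)\simeq\Map_{\Rig_k}(\theta,\fB A),
\]
naturally in $A$ and $\theta$. So the fully faithful functor $\fB\colon\LL\to\Rig_k$ is equivariant along $s$. Now $r$ is defined by the action on the mapping spaces among the objects $\fB A_J$. On these, $\Aut(\cE_n)$ acts tautologically. So $r\circ s\simeq\id$.
\end{proof}

\subsection{Case $n\leq3$}

For any $n\geq 2$, let $\cU\simeq\sB\Aut(U)$ be the component of $U$ in the space of functors $\Rig_k\to\Cat$. The group $G$ acts on $\cU$ by Corollary~\ref{forget}. The group $\sO(1)$ acts by taking opposite categories.

\begin{observation}\label{objects}
Passing to spaces of objects is $\sO(1)$-invariant, so it defines a map
\[
\cU_{h\sO(1)}\longrightarrow\sB\Aut(\Obj)\simeq\sB\Aut(T_k).
\]
This map is an equivalence. Indeed, $\Aut(\Obj)$ is the space of objects of length one in $T_k$. By Lemma~\ref{operations}, $\Omega\cU$ is the subgroup of positive ones, which has index two. The duality $U^{\op}\simeq U$ is a loop in $\cU_{h\sO(1)}$ that maps to a negative one.
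\end{observation}

\begin{lemma}\label{low}
Let $k\leq2$. Then $\cU_{h\sO(1)}\simeq\RP^k$ and $\cU\simeq S^k$. The basic action identifies $\sO(k)$ with the stabilizer of $U$ in $G$.
\end{lemma}

\begin{proof}
In the definition of a framed tangle, replace the vertical line by an arbitrary point of $\RP^k$. This gives a map $\RP^k\to\sB\Aut(T_k)$. On loop spaces, it sends a loop to the point framed by that loop. Since $\Bord_k$ is complete, the map is an equivalence. The first statement follows from Observation~\ref{objects}.

Let $K$ be the stabilizer. It acts on the operad of natural operations on $U$. Let $Z$ be the suboperad of operations that become equivalences whenever all variables but one are set to the unit. By Lemma~\ref{operations} and completeness,
\[
Z(m)\simeq\Conf_m(\RR^k)\times(\Omega S^k)^m .
\]
The operad $Z$ is unital, so it maps canonically to the cocartesian operad on the groupoid $\sB Z(1)$ \cite[\S2.4.3]{Lu2}. Let $Z^{\sf red}$ be the base change of $Z$ to the cocartesian operad on the base point. Thus $Z^{\sf red}(m)$ is the fiber of the projection $Z(m)\to Z(1)^m$.

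Since $\cE_k(0)$ and $\cE_k(1)$ are contractible, the structure map $\cE_k\to Z$ lifts uniquely to $Z^{\sf red}$. In arity $m$, the structure map is the inclusion of the configurations with standard framings. So the lift is an equivalence. We obtain a homomorphism $K\to\Aut(\cE_k)$, along which the inclusion $\Rig_k\subset\Alg_{\cE_k}(\Cat)$ is equivariant over $\Cat$. This shows that the composite $K\to\Aut(\cE_k)\to K$ with the evident homomorphism is the identity. The other composite is the identity because $\cE_k\to Z^{\sf red}$ is $\Aut(\cE_k)$-equivariant.

Finally, $\sO(k)\to\Aut(\cE_k)$ is an equivalence. For $k=1$ this is elementary, and for $k=2$ it is a theorem of Horel \cite{Ho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Lemma~\ref{low} gives a fiber sequence
\[
S^k\longrightarrow\sB\sO(k)\longrightarrow\sB G.
\]
Through $r$, the group $G$ acts on the sphere $\cE_n(2)\simeq S^k$, and $\sO(k)$ acts by the standard representation $\RR^k\oplus\RR$. Reflections act with degree $-1$, so $\pi_0G\cong\pi_0\sO(k)=\ZZ/2$.

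Let $k=1$. Then $\pi_1G\cong\pi_1\cU=\ZZ$, and the higher homotopy groups vanish. Reversing the monoidal structure exchanges left and right double duals, so $\pi_0G$ acts on $\pi_1G$ by the sign. The map $\sB\sO(1)\to\sB G$ is a section of $\sB G\to\sB\pi_0G$. These facts characterize $\sB\sO(2)$.

Let $k=2$. The group $G$ fibers over $S^2$ with fiber $\sO(2)$, so it is a finite loop space. Its identity component $G^\circ$ is a circle fibration over $S^2$. By Hopf's theorem, the rational cohomology of $G^\circ$ is exterior on odd generators, so it is that of $S^3$. Thus $G$ has rank one. The map $\sB\SO(2)\to\sB G$ has finite fiber, so it is a maximal torus.

By Andersen--Grodal \cite[Theorem~1.3]{AG}, a finite loop space with a maximal torus is equivalent, as a loop space, to a compact Lie group. So we may assume that $G$ is a compact Lie group, with $G^\circ$ equal to $\mathsf{SU}(2)$ or $\SO(3)$. The spherical fibration over $\sB G^\circ$ with fiber $\cE_3(2)$ has $w_2\neq0$, as one sees by restricting to $\sB\SO(2)$. This excludes $\mathsf{SU}(2)$. Since $\SO(3)$ has trivial center and no outer automorphisms, $G\cong\SO(3)\times\ZZ/2\cong\sO(3)$.
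\end{proof}

\subsection{Case of $(g,d)$-categories}\label{sec.final}

\begin{lemma}\label{lines}
For $n\geq4$, there is an $\sO(1)$-equivariant equivalence $\cU\simeq\Map(\cE_1,\cE_n)$.
\end{lemma}

\begin{proof}
Let $U'\in\cU$. The endomorphisms of the unit in $U'\cR$ form a functor of $\cR$ that is uniquely equivalent to $\End(\uno)$. Composition in $U'\cR$ makes this functor a monoid, and so defines a map of operads $\cE_1\to\cE_n$. We obtain an $\sO(1)$-equivariant map $\cU\to\Map(\cE_1,\cE_n)$.

The target is the space of monoid structures on $A\in\Fun(\LL,\Spaces)$ that add degrees. By Lemma~\ref{connected} it is connected. Its loop space is the space of degree-preserving natural monoid maps $A\to A$. This is $H(\ast)$, where $\ast\to T_\infty$ selects the positive point. On loop spaces, our map restricts an automorphism of $U$ to the objects $\fB A$. Through Lemma~\ref{operations}, this is the equivalence of Theorem~\ref{convergence} for $\cC=\ast$.
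\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We pass to $(g,d)$-categories by the method of \cite{AF1}, using Joyal's categories $\bTheta_d$ (see \cite{Re}). For an $(\infty,d)$-category $\cC$ and $\nu\in\bTheta_{d-1}$, let $\cC\langle\nu\rangle$ be the category with the same objects and with mapping spaces $\Map(\nu,\cC(x,y))$. This defines a fully faithful, product-preserving functor from $(\infty,d)$-categories to $\Fun(\bTheta_{d-1}^{\op},\Cat)$. It identifies the rigid $k$-monoidal $(g,d)$-categories with a full subcategory of $\Fun(\bTheta_{d-1}^{\op},\Rig_k)$. Membership depends only on the composite with $U$, so this subcategory is $G$-invariant by Corollary~\ref{forget}. The automorphism group of each of its objects is a $g$-type. With Theorem~\ref{main}, this proves (1).

By Lemmas~\ref{low} and~\ref{lines}, $\cU\simeq M_n$. By Observation~\ref{objects}, $\sB\Aut(\Obj)\simeq(M_n)_{h\sO(1)}$. The functor of morphisms is invariant under taking opposites, so $\Omega(\cU_{h\sO(1)})$ acts on it as well. The maps $G\to\cU\to\cU_{h\sO(1)}$ relate all of these actions. Applying them for each $\nu$ proves (3).

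For (2), let $U_d$ be the forgetful functor from rigid $k$-monoidal $(\infty,d)$-categories to $(\infty,d)$-categories. The natural symmetries are the automorphisms of $U_d$ as an $\cE_k$-algebra in the functor category. Restricting them to $(\infty,1)$-categories is left inverse to the action of $\Omega G$ just constructed. So it suffices to show that restriction is an equivalence
\begin{equation}\label{last}
\Nat(U_d^{\times m},U_d)\longrightarrow\Nat(U^{\times m},U)\qquad(m\geq0).
\end{equation}

Let $\cC$ be a finite disjoint union of objects of $\bTheta_d$. Each $\cC\langle\nu\rangle$ is loop-free. By Proposition~\ref{labels}, the presheaf $\nu\mapsto F_k(\cC\langle\nu\rangle)$ has a constant space of objects. Its presheaves of morphisms are colimits, indexed by spaces, of finite products of those of $\cC$. The conditions that define $(\infty,d-1)$-categories among presheaves on $\bTheta_{d-1}$ involve only weakly contractible limits, so they are preserved by such colimits. So this presheaf is an $(\infty,d)$-category. It is therefore the free rigid $k$-monoidal $(\infty,d)$-category on $\cC$.

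The proof of Lemma~\ref{operations} now applies with $\bTheta_d$ in place of $\bDelta$. Indeed, the only natural functor $\cC\to\cC$, for $\cC\in\bTheta_d$, is the identity, by induction on cells. There is no natural functor $\cC\to\cC^{\op}$, since there is none on $\bDelta$. So both sides of (\ref{last}) are the space of positive objects of $F_k\{1,\dots,m\}$.
\end{proof}

\end{document}
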